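\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\w}{\mathsf w}
\newcommand{\dd}{\mathsf d}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Conductivity of interacting quasi-periodic fermions]{Vanishing conductivity and a Mott-type bound for interacting fermions in a quasi-periodic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study spinless fermions on $\Z^d$ with weak hopping and weak interactions in a cosine-type or monotone quasi-periodic potential, at a Diophantine density. The system has no spectral gap. A Nash--Moser iteration brings its Hamiltonian to a normal form, uniformly in the phase and the volume. We deduce that the zero temperature dc conductivity vanishes on every bond and for every phase, which answers a question of Mastropietro. At temperature $T$, the Kubo conductivity measure of $[-\nu,\nu]$ is at most $C\exp(-c\nu^{-1/\tau})+C\exp(-cT^{-1/(\tau+1)})$, where $\tau\ge d$ is the Diophantine exponent. For $\tau=d$ the second exponent is that of Mott's law. Finally, the current left by a slowly switched electric field vanishes to all orders.
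\end{abstract}

\maketitle

\section{Introduction}

An Anderson insulator has excitations of arbitrarily small energy, and yet carries no direct current at zero temperature. Whether this survives an interaction between the particles is an old question, going back to Fleishman and Anderson \cite{FA80} (see also \cite{BAA06}). At a low temperature $T$ one expects at most the hopping conductivity $\exp(-cT^{-1/(d+1)})$ predicted by Mott \cite{Mot69}. A basic model for the question describes spinless fermions on a finite set $\Lambda\subset\Z^d$ by
\begin{equation}\label{model}
H_\Lambda(x)=\sum_{n}f(x+n\cdot\omega)N_n+\sum_{n\ne m}\Big(\phi(n-m)a_n^*a_m+\tfrac12\psi(n-m)N_nN_m\Big).
\end{equation}
The sums run over $\Lambda$, the $a_n$ are fermionic annihilation operators, $N_n=a_n^*a_n$, $x\in\T=\R/\Z$ is the phase and $\omega\in\R^d$ is the frequency. A cosine potential with nearest neighbor $\phi,\psi$ gives the interacting Aubry--Andr\'e model.

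Much is known if either the interaction or the low energy excitations are absent. For the Anderson model, Klein, Lenoble and M\"uller \cite{KLM07} bounded the conductivity measure at low frequency, and De Roeck, Elgart and Fraas \cite{DEF24} derived Kubo's formula. For interacting systems with a spectral gap, response theory was established in \cite{BDF18,Teu20}; see \cite{GLMP24} for low temperatures. Mott's law has been proved for classical hopping models \cite{FSS06,FM08}. Imbrie's work on many-body localization \cite{Imb16} concerns random spin chains and assumes a bound on level attraction.

The closest results on \eqref{model} are due to Mastropietro. By a renormalization group analysis he proved exponential decay of ground state correlations, first for $d=1$ \cite{Mas17} and then in every dimension \cite{Mas21}, under Diophantine conditions on the frequency and the chemical potential. In \cite{Mas21} he also showed that the zero temperature Drude weight vanishes. His estimates do not reach the conductivity, and he asked whether it vanishes too, or does so only after an average over the phase.

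The purpose of this paper is to prove that it vanishes for every phase. We also bound the conductivity at low frequency and positive temperature, and we treat the true dynamics in a finite field.

Our method comes from the one-particle theory. Bellissard, Lima and Scoppola \cite{BLS83} diagonalized operators with monotone potentials in an algebra of covariant kernels, using that monotonicity keeps the small divisors under control throughout a KAM scheme. Shi and Wen \cite{SW23}, building on \cite{Shi23}, combined this with smoothing operators and an $\ell^1$-type kernel norm. They obtained a Nash--Moser diagonalization that is uniform in the phase and allows power-law hopping. For later one-particle results see \cite{CSZ25,KPS25,CSW26}.

We carry the scheme of \cite{SW23} over to Fock space. There a full diagonalization is out of reach, since the excited levels resonate with each other. However, monotonicity of $f$ near the Fermi level implies that a set of diameter $\ell$ contains at most one site whose excitation energy is much smaller than $\ell^{-\tau}$. We remove only the terms that couple the remaining sites to their vacuum. What is left is not small compared with the divisors, so it has to stay inside the homological equation. The main new estimate, Lemma \ref{rel}, shows that it is \emph{relatively} small there, with no loss of derivatives. The same estimate then lets us write the position operator as a commutator with the Hamiltonian, any number of times, up to terms that a cold state does not see.

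Several other ideas are borrowed. Counterterms appear in \cite{Cra83,Pos83}, and their use to fix the density, with a parity argument for two Fermi points, is from \cite{Mas17}. Norms weighted by excitation energies go back to \cite{KT83,DK02}, and KAM schemes for gapped ground states to \cite{BHM10,DS17}. Transport is bounded through approximate commutator equations in \cite{DH14}. Section \ref{s7} follows the adiabatic expansions of \cite{BDF18,Teu20}.

\subsection{Main results}
Fix a density $\rho\in(0,1)$. We allow two classes of $1$-periodic potentials, each with a set $\mathcal F$ of Fermi points.
\begin{itemize}
\item[(C)] $f\in C^1(\R)$ is even and $f'>0$ on $(0,\frac12)$. Put $y_F=\rho/2$ and $\mathcal F=\{\pm y_F\}$. An example is $-\cos2\pi y$.
\item[(M)] On $[0,1)$, $f$ agrees with a function in $C^1([0,1])$ with positive derivative. Put $y_F=\rho$ and $\mathcal F=\{y_F\}$. An example is the fractional part of $y$.
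\end{itemize}
Let $|k|=\max_i|k_i|$ and $\langle k\rangle=\max(1,|k|)$. We assume, for some $\tau\ge d$ and $\gamma>0$, that
\begin{equation}\label{DC}
\|k\cdot\omega\|_\T\ge\gamma|k|^{-\tau}\quad(k\ne0),\qquad \|\rho-k\cdot\omega\|_\T\ge\gamma\langle k\rangle^{-\tau}\quad(k\in\Z^d).
\end{equation}
If $\tau>d$, almost every $(\omega,\rho)$ satisfies \eqref{DC} with some $\gamma$. For rational $\rho$ the second condition follows from the first with a smaller $\gamma$.

The functions $\phi,\psi$ are real and even. Fix $\xi\ge0$ and $s=2\tau+4d+6+r$ with $r\ge4$, and put
\[
\ep=\sum_{k\ne0}(|\phi(k)|+|\psi(k)|)e^{\xi|k|}|k|^s .
\]
The case $\xi>0$ covers finite range couplings, and $\xi=0$ covers power laws. Unless stated otherwise, $C,c>0$ depend only on $d,\tau,\gamma,f,\xi,s$. We write
\[
N_\Lambda=\sum_{n\in\Lambda}N_n,\qquad P=\sum_{n\in\Lambda}n_1N_n .
\]
An operator is \emph{real} if it is a polynomial in the $a_n,a_n^*$ with real coefficients, and \emph{neutral} if it commutes with the particle number.

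\subsubsection{Normal form}
The first theorem is the tool for the other three. It uses the language of Sections \ref{s2} and \ref{s3}. A \emph{kernel} $A$ is a family of local operators $A_X$ indexed by finite sets $X$, and $A^\Lambda=\sum_{X\subset\Lambda}A_X$. The kernel $H_0$ has the terms $(f(x+n\cdot\omega)-f(y_F))N_n$. The weights are
\[
\ell(X)=\max(1,\operatorname{diam}X),\quad \w_{\xi,r}=e^{\xi\ell}(1+\ell)^r,\quad h(X)=\max_{n\in X}h_n,
\]
where $h_n=\dist(n,\Lambda^c)$.

\begin{thm}\label{nf}
There is $\ep_0=\ep_0(d,\tau,\gamma,f,\xi,s)>0$ such that, if $\ep\le\ep_0$, there is a number $\mu=f(y_F)+O(\ep)$ with the following property. For every $x$ and every finite $\Lambda$ there is a real neutral unitary $U$ such that
\[
U(H_\Lambda(x)-\mu N_\Lambda)U^*=(H_0+D+B)^\Lambda,\qquad UPU^*=P+\Gamma^\Lambda .
\]
The kernels $D,B,\Gamma$ are real and self-adjoint, $D$ is normal in the sense of Definition \ref{normal}, and only $B$ depends on $\Lambda$. With $a=\tau+3d+3$,
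\[
\|D\|_{3,\ell^a\w_{\xi,r}}+\|\Gamma\|_{3,\w_{\xi,r}}+\|B\|_{3,(1+h)\w_{\xi,r-1}}\le C\ep .
\]
\end{thm}

From now on $\ep\le\ep_0$, and $\mu$ is this number. Let $\langle\cdot\rangle$ be the Gibbs state of $H_\Lambda(x)-\mu N_\Lambda$ at temperature $T\ge0$. For $T=0$ it is the normalized projection onto the ground states.

\begin{rem}
At $T=0$ the density tends to $\rho$, and particles can be added or removed in the bulk at arbitrarily small cost (Remark \ref{gapless}). So $\mu$ does not lie in a gap.
\end{rem}

\subsubsection{Vanishing of the dc conductivity}
Let $j=i(a_n^*a_m-a_m^*a_n)$ be the current operator of a bond $\{n,m\}$, and let $j(t)$ be its Heisenberg evolution. The linear response of $j$ to a uniform field, switched on at rate $\eta$, is Kubo's expression
\[
\sigma_{nm}(\eta)=i\int_0^\infty e^{-\eta t}\langle[j(t),P]\rangle\,dt .
\]

\begin{thm}\label{dc}
Let $\xi>0$. For every $x$, every bond and every $\eta\in(0,1]$,
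\[
\limsup_{\Lambda\uparrow\Z^d,\ T\to0}|\sigma_{nm}(\eta)|\le C\eta ,
\]
where $C$ may also depend on $|n-m|$. In particular the zero temperature dc conductivity vanishes.
\end{thm}

\begin{rem}
The limit may be taken along any sequence of pairs $(\Lambda,T)$, hence in either order. There is no average over $x$ or over space. Vanishing of the Drude weight is the weaker statement $\sigma_{nm}(\eta)=o(\eta^{-1})$.
\end{rem}

\subsubsection{A Mott-type bound}
Let $E_\alpha$ be the eigenvalues of $H_\Lambda(x)-\mu N_\Lambda$, and $\pi_\alpha$ their Gibbs weights. The conductivity measure (cf. \cite{KLM07,BP16}) is the positive measure
\begin{equation}\label{Sigma}
\Sigma_{\Lambda,T}=\frac1{|\Lambda|}\sum_{\alpha,\beta}(\pi_\alpha-\pi_\beta)(E_\beta-E_\alpha)|P_{\alpha\beta}|^2\,\delta_{E_\alpha-E_\beta}.
\end{equation}
The bulk conductivity at rate $\eta$ is $\sigma(\eta)=\int\eta(\eta^2+\nu^2)^{-1}\Sigma_{\Lambda,T}(d\nu)$.

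\begin{thm}\label{mott}
Let $\Lambda=[-l,l]^d\cap\Z^d$, $x\in\T$, $T\ge0$ and $\nu>0$. If $\xi>0$, then
\[
\limsup_{l\to\infty}\Sigma_{\Lambda,T}([-\nu,\nu])\le C\exp(-c\nu^{-1/\tau})+C\exp(-cT^{-1/(\tau+1)}).
\]
If $\xi=0$, the left side is at most $C(\nu^k+T^k)$ for any given $k$, provided that $s\ge s(k,d,\tau)$.
\end{thm}

\begin{rem}
For $\xi>0$ the Drude weight at temperature $T$, which is the atom at $0$ of a limit of $\Sigma_{\Lambda,T}$, is thus at most $C\exp(-cT^{-1/(\tau+1)})$. An integration by parts also gives
\[
\limsup_{l\to\infty}\sigma(\eta)\le C\eta+C\eta^{-1}\exp(-cT^{-1/(\tau+1)}).
\]
For $\tau=d$, for instance at the golden mean and half filling in $d=1$, the exponent is Mott's. We know of no earlier bound of this kind for an interacting gapless Hamiltonian. It is only an upper bound, and it does not control the limit $\eta\to0$ at fixed $T>0$.
\end{rem}

\subsubsection{Response to a finite field}
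Fix $g\in C^\infty(\R)$ with $g=0$ on $(-\infty,0]$ and $g=1$ on $[1,\infty)$. Start from $\langle\cdot\rangle$ at time $0$, and evolve with $H_\Lambda(x)-\mathcal Eg(\eta t)P$. Write $\langle\cdot\rangle_t$ for the state at time $t$.

\begin{thm}\label{field}
Let $\xi>0$ and $k\ge1$. For every $x$, every bond, all $\mathcal E,\eta\in(0,1]$ and all $t\ge1/\eta$,
\[
\limsup_{\Lambda\uparrow\Z^d,\ T\to0}|\langle j\rangle_t|\le C(\mathcal E+\eta)^k\,t^{d+1},
\]
where $C$ may also depend on $k$, $g$ and $|n-m|$.
\end{thm}

\begin{rem}
If $\eta$ is a positive power of $\mathcal E$, the current after the switching is smaller than any power of $\mathcal E$, up to times given by any power of $1/\mathcal E$.
\end{rem}

\subsection{Structure of the paper}
Section \ref{s2} sets up resonances, kernels and smoothing. Section \ref{s3} solves the homological equation and runs the iteration. Theorems \ref{nf}, \ref{dc}, \ref{mott} and \ref{field} are proved in Sections \ref{s4}, \ref{s5}, \ref{s6} and \ref{s7}. Two elementary lemmas are proved in the appendix.

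\section{Preliminaries}\label{s2}

\subsection{Resonant sites}
Put $v=f-f(y_F)$ and $u(y)=\dist_\T(y,\mathcal F)$. Since $\|\rho\|_\T\ge\gamma$, there is $L=L(f,\gamma)\ge1$ such that
\[
L^{-1}u\le|v|\le Lu
\]
and $v$ is $L$-Lipschitz, on $\R$ in case (C) and on each $[k,k+1)$ in case (M). Write $v_n=v(x+n\cdot\omega)$ and $u_n=u(x+n\cdot\omega)$. Two Fermi points differ by $0$ or $\pm\rho$, so \eqref{DC} gives
\[
u_n+u_m\ge\gamma|n-m|^{-\tau}\qquad(n\ne m).
\]
Let $\delta_k=\delta k^{-\tau}$, where $\delta\in[\gamma/16L^2,\gamma/8L^2]$ is fixed in Lemma \ref{thr}. For a finite nonempty set $X$ put $\delta_X=\delta_{\ell(X)}$. A site $n\in X$ is \emph{$X$-resonant} if $u_n\le\delta_X$. In that case
\begin{equation}\label{sep}
u_m\ge4L^2\delta_X,\qquad |v_m|\ge4L\delta_X\qquad(m\in X\setminus\{n\}).
\end{equation}
So $X$ has at most one resonant site.

Let $I_X(x)$ be the largest interval with $x\in I_X(x)\subset[x-\delta_X/2,x+\delta_X/2]$ on which the following functions of $x'$ are constant for all $m\in X$:
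\begin{itemize}
\item the indicators of $u(x'+m\cdot\omega)\le\delta_k$, for $1\le k\le\ell(X)$;
\item in case (M), the integer part of $x'+m\cdot\omega$.
\end{itemize}
This interval may be a point. Note that $I_Z(x)\subset I_X(x)$ if $X\subset Z$. Put $a_0=\tau+d+3$, so that $a=a_0+2d$.

\begin{lem}\label{thr}
One can choose $\delta$ and $c_1>0$ so that, whenever $0\in X$, the interval $I_X(y_F)$ contains every $y$ with $|y-y_F|\le c_1\ell(X)^{-a_0}$.
\end{lem}

The proof is in the appendix.

\subsection{Kernels and their commutators}
Given $x$, put $b_n=a_n$ if $v_n\ge0$ and $b_n=a_n^*$ if $v_n<0$. With $q_n=b_n^*b_n$ we have $v_nN_n=|v_n|q_n+\mathrm{const}$. A neutral operator on the sites of $X$ has a unique expansion in neutral \emph{monomials}
\[
M=b_S^*b_{S'},\qquad S,S'\subset X,
\]
where $b_S^*$ and $b_{S'}$ are products in lexicographic order. These monomials are even and have norm one. We put $\supp M=S\cup S'$. Relative to $X$, we call $M$
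\begin{itemize}
\item \emph{hard} if both $S$ and $S'$ contain a site that is not $X$-resonant;
\item \emph{off-diagonal} if exactly one of them does;
\item \emph{soft} if neither does.
\end{itemize}
By neutrality the only soft monomials are $1$ and $q_n$, with $n$ the $X$-resonant site. A monomial that is hard relative to $X$ is hard relative to every larger set.

Let $\Pi_X$ keep the off-diagonal monomials and delete the others. As the phase moves in $I_X(x)$, the operators $b_n$ can change only at the resonant site, where $b_n\leftrightarrow b_n^*$ and $q_n\leftrightarrow1-q_n$. This preserves the span of each class. Hence \emph{$\Pi_X$ is constant on $I_X(x)$}.

A \emph{kernel} is a family $A=(A_X(x))$ of neutral operators on the sites of $X$, indexed by $x\in\T$ and by finite nonempty sets $X$, called \emph{labels}. We put $(\Pi A)_X=\Pi_XA_X$. For $x'\in I_X(x)$, expand $A_X(x')=\sum_Mc_M(x')M$ in the monomials belonging to $x$. Define
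\[
|c|_{X,x}=\sup_{I_X(x)}|c|+\delta_X\Lip_{I_X(x)}(c),\qquad \|A_X\|_x=\sum_M|c_M|_{X,x}.
\]
The norm $|\cdot|_{X,x}$ is submultiplicative and decreases as $X$ grows. For $\kappa\ge1$ and a positive weight $\w$, put
\[
\|A\|_{\kappa,\w}=\sup_{x,n}\sum_{X\ni n}\|A_X\|_x\,e^{\kappa|X|}\w(X).
\]
Commutators are defined by
\[
[W,A]_Z=\sum_{X\cup Y=Z,\ X\cap Y\ne\emptyset}[W_Y,A_X].
\]
Even operators on disjoint sets commute, so $[W,A]^\Lambda=[W^\Lambda,A^\Lambda]$.

We say that $\w$ \emph{controls} $\w'$ if $\w'(X\cup Y)\le\w'(X)\w(Y)$ whenever $X\cap Y\ne\emptyset$. For example, $\w_{\xi,r}$ controls itself and $(1+h)\w_{\xi,r-1}$, and $1+\ell$ controls $1+h$.

\begin{lem}\label{br}
Let $\w$ control $\w'$, let $\zeta>0$ and $\kappa-\zeta\ge1$. Then
\[
\|[W,A]\|_{\kappa-\zeta,\w'}\le4\zeta^{-1}\|W\|_{\kappa,\w}\|A\|_{\kappa,\w'} .
\]
If $\|W\|_{\kappa,\w}\le\zeta/24$, then also
\[
\sum_{i\ge1}\frac1{i!}\|\ad_W^iA\|_{\kappa-\zeta,\w'}\le24\zeta^{-1}\|W\|_{\kappa,\w}\|A\|_{\kappa,\w'}.
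\]
\end{lem}

The proof is in the appendix.

A kernel is \emph{symmetric} if it is real and covariant. Covariant means that $A_{X+n}(x)$ is the translate by $n$ of $A_X(x+n\cdot\omega)$ and, in case (C), that $A_{-X}(-x)$ is the image of $A_X(x)$ under $a_n\mapsto a_{-n}$. Commutators and $\Pi$ preserve symmetry. We have
\[
H_\Lambda(x)=(H_0+V)^\Lambda+f(y_F)N_\Lambda,
\]
where $H_0$ has the labels $\{n\}$, $V$ has the labels $\{n,m\}$, and both are symmetric.

\subsection{Smoothing}
Let $\mathcal S_\theta$ delete all labels with $\ell(X)>\theta$, and let $\mathcal S_\infty$ be the identity. The weight
\[
\mathsf m_\theta=e^{\xi\ell}(1+\ell/\theta)^s
\]
controls itself and decreases in $\theta$. It combines the low and the high norm of a tame estimate in one quantity. Comparing the weights for $\ell>\theta'$ gives
\begin{equation}\label{sm}
\|(1-\mathcal S_{\theta'})A\|_{\kappa,\mathsf m_{\theta'}}\le(2\theta/\theta')^s\|A\|_{\kappa,\mathsf m_\theta}\qquad(\theta\le\theta').
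\end{equation}
We will also use $|X|\le(2\ell(X))^d$.

\section{The Nash--Moser iteration}\label{s3}

\subsection{The homological equation}
In this subsection $\kappa\ge1$, and $\w$ is a function of $\ell$ that controls itself. Constants do not depend on $\kappa$ or $\w$.

For a monomial $M$ that is off-diagonal relative to $Y$, put
\[
e_m=\max(u_m,\delta_Y),\qquad e(M)=\sum_{m\in\supp M}e_m .
\]
If $W=\Pi W$, define $\|W\|^\sharp_{\kappa,\w}$ like $\|W\|_{\kappa,\w}$, with each $|c_M|_{Y,x}$ multiplied by $e(M)$. Since $e(M)\ge\delta_Y$,
\begin{equation}\label{loss}
\|W\|_{\kappa,\w}\le C\|W\|^\sharp_{\kappa,\ell^\tau\w}.
\end{equation}

\begin{lem}\label{div}
If $G=\Pi G$, there is a unique $W=\Pi W$ with $[H_0,W]=G$. It has the same labels as $G$, and $\|W\|^\sharp_{\kappa,\w}\le C\|G\|_{\kappa,\w}$.
\end{lem}

\begin{proof}
Let $M=b_S^*b_{S'}$ be off-diagonal relative to $Y$, and let $x'\in I_Y(x)$. Then $[H_0^Y(x'),M]=\Delta(x')M$ for a real number $\Delta(x')$. Passing to the adjoint if necessary, assume that the nonresonant sites of $\supp M$ form a nonempty subset $S^\circ$ of $S\setminus S'$. Then $\Delta(x')$ equals $\sum_{m\in S^\circ}|v(x'+m\cdot\omega)|$ plus a possible contribution of the resonant site, of modulus at most $L\delta_Y$. By \eqref{sep} at the phase $x'$, that contribution is at most a quarter of the sum. Moreover $u(x'+m\cdot\omega)\ge u_m/2$ for $m\in S^\circ$. Hence
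\[
\Delta(x')\ge\frac3{8L}\sum_{m\in S^\circ}u_m\ge\frac3{16L}e(M).
\]
Also $\delta_Y\Lip(\Delta)\le L\delta_Y|\supp M|\le Le(M)$. Therefore $|1/\Delta|_{Y,x}\le C/e(M)$, and it remains to divide each coefficient of $G$ by its $\Delta$.
\end{proof}

\begin{defn}\label{normal}
A symmetric self-adjoint kernel $D$ is \emph{normal} if $\Pi D=0$ and, for every $X\ni0$, the coefficient of $q_0$ in $D_X(y_F)$ vanishes.
\end{defn}

For a normal kernel put
\[
\dd_X=\ell(X)^{a_0}\Big(\|D_X\|_x+\sum_{n\in X}\big(\|D_{X-n}\|_{y_F}+\|D_{n-X}\|_{y_F}\big)\Big).
\]
Each set $X'\ni0$ arises as $X-n$ from exactly $|X'|$ pairs $(X,n)$ with $X$ containing a given site. Hence
\begin{equation}\label{dsum}
\sup_{x,m}\sum_{X\ni m}|X|\,\dd_X\,e^{\kappa|X|}\w(X)\le C\|D\|_{\kappa,\ell^a\w}.
\end{equation}

The next lemma says that the corrections to the one-particle energies do not move the Fermi points. It plays the role of the stability of monotonicity in \cite{BLS83,SW23}.

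\begin{lem}\label{soft}
Let $D$ be normal, let $n$ be $X$-resonant, and let $c$ be the coefficient of $q_n$ in $D_X$. Then $|c(x)|\le C\dd_Xu_n$ and $\Lip_{I_X(x)}(c)\le C\dd_X$.
\end{lem}

\begin{proof}
The second bound holds because $\delta_X^{-1}\le C\ell(X)^{a_0}$. The first is clear if $u_n>c_1\ell(X)^{-a_0}$. Otherwise $x+n\cdot\omega\equiv\pm y$ modulo $1$, with $|y-y_F|=u_n$, where the minus sign occurs only in case (C). Put $X'=\pm(X-n)$. By Lemma \ref{thr}, $y\in I_{X'}(y_F)$. By covariance, $c(x)$ is up to sign the coefficient of $q_0$ in $D_{X'}(y)$, expanded in the monomials belonging to $y_F$. That coefficient vanishes at $y_F$ and has Lipschitz constant at most $\delta_X^{-1}\|D_{X'}\|_{y_F}$.
\end{proof}

We come to the main estimate. Neither $\kappa$ nor $\w$ is lowered in it.

\begin{lem}\label{rel}
If $D$ is normal and $W=\Pi W$, then
\[
\|\Pi[W,D]\|_{\kappa,\w}\le C\|D\|_{\kappa,\ell^a\w}\|W\|^\sharp_{\kappa,\w}.
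\]
\end{lem}

\begin{proof}
Let $M'$ be a monomial of $W_Y$, let $X\cap Y\ne\emptyset$, and put $Z=X\cup Y$. We claim that
\begin{equation}\label{local}
\|\Pi_Z[M',D_X]\|_x\le C\,2^{|X\cap Y|}\,\dd_X\sum_{m\in X\cap\supp M'}e_m ,
\end{equation}
where the norm on the left is that of the label $Z$. Consider a term $cM$ of $D_X$ with $\supp M\cap\supp M'\ne\emptyset$. The other terms commute with $M'$. There are three cases.

\emph{Case 1: $M=q_n$ is soft.} Then $[M',M]$ is $0$ or $\pm M'$. By Lemma \ref{soft} and $\delta_Z\le\delta_Y$,
\[
|c|_{Z,x}\le|c(x)|+2\delta_Z\Lip(c)\le C\dd_X(u_n+\delta_Y)\le C\dd_Xe_n .
\]

\emph{Case 2: $M$ is hard, and the supports meet only at the $X$-resonant site.} Then $M=b_S^*b_{S'}$ has nonresonant sites $m\in S$ and $m'\in S'$, and $M'$ acts on neither. So every monomial of $[M',M]$ contains $b_m^*$ and $b_{m'}$. These monomials are hard, and $\Pi_Z[M',M]=0$.

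\emph{Case 3: $M$ is hard, and the supports share a site $m$ with $u_m>\delta_X$.} A product of $M$ and $M'$ is a signed sum of at most $2^{|X\cap Y|}$ monomials. Since $1\le e_m/\delta_X$, the term contributes at most $2\cdot2^{|X\cap Y|}|c|_{X,x}\,e_m/\delta_X$.

Summing over $M$ proves \eqref{local}. Now multiply \eqref{local} by $|c_{M'}|_{Y,x}e^{\kappa|Z|}\w(Z)$, and use
\[
2^{|X\cap Y|}e^{\kappa|Z|}\w(Z)\le e^{\kappa|X|}\w(X)\,e^{\kappa|Y|}\w(Y).
\]
We sum over all $X,Y,M'$ such that $Z$ contains a given site. If that site is in $Y$, sum first over $X\ni m$ and then over $m\in\supp M'$, which produces $e(M')$. If it is in $X$, use $e_m\le e(M')$, and sum first over $M'$ and $Y\ni m$ and then over $m\in X$, which produces $|X|$. In both cases \eqref{dsum} finishes the proof.
\end{proof}

\begin{lem}\label{hom}
There is $c_0>0$ with the following property. Let $D$ be normal with $\|D\|_{\kappa,\ell^a\w}\le c_0$, and let $1\le\theta\le\infty$. There is a linear map $A\mapsto W=\mathcal S_\theta\Pi W$ such that
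\[
\mathcal S_\theta\Pi[H_0+D,W]=\mathcal S_\theta\Pi A,
\]
\[
\|W\|^\sharp_{\kappa,\w}\le C\|A\|_{\kappa,\w},\quad \|[H_0,W]\|_{\kappa,\w}\le2\|A\|_{\kappa,\w},\quad \|\Pi[W,D]\|_{\kappa,\w}\le\|A\|_{\kappa,\w}.
\]
It preserves reality and covariance, and $W^*=-W$ if $A^*=A$.
\end{lem}

\begin{proof}
In terms of $G=[H_0,W]$, the equation reads $G=\mathcal S_\theta\Pi(A+[W,D])$. By Lemmas \ref{div} and \ref{rel}, the linear map $G\mapsto\Pi[W,D]$ has norm at most $\frac12$ if $c_0$ is small. So a Neumann series solves the equation, with the stated bounds. Every term of the series has the stated symmetries.
\end{proof}

New terms are made normal by a shift of the chemical potential.

\begin{lem}\label{ct}
Let $F=\mathcal S_\theta F$ be symmetric and self-adjoint, with $\Pi F=0$, and let $\w\ge1$. There is a kernel $\mathcal C=\mathcal S_\theta\mathcal C$ such that $F-\mathcal C$ is normal, $\|\mathcal C\|_{\kappa,\w}\le C\theta^d\|F\|_{\kappa,\w}$, and
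\[
\mathcal C^\Lambda=\mu_FN_\Lambda+\sum_{n\in\Lambda}\beta_nN_n .
\]
Here $\mu_F$ is a real number independent of $x$ and $\Lambda$, and $|\mu_F|,|\beta_n|\le\|F\|_{\kappa,\w}$. Moreover $\beta_n$ is constant on $I_{\{n\}}(x)$, and $\beta_n=0$ if $h_n>\theta$.
\end{lem}

\begin{proof}
For $X\ni0$ let $\mu_X$ be the coefficient of $q_0=N_0$ in $F_X(y_F)$, and put $\mu_F=\sum_{X\ni0}\mu_X$. In case (M) let $\mu_X(y)=\mu_X$. In case (C) let
\[
\mu_X(y)=\mu_{\pm X}\quad\text{if }\|y\mp y_F\|_\T\le\delta_1,\qquad \mu_X(y)=\tfrac12(\mu_X+\mu_{-X})\quad\text{otherwise}.
\]
In both cases $\sum_{X\ni0}\mu_X(y)=\mu_F$ for all $y$. Define
\[
\mathcal C_X(x)=\sum_{n\in X}\mu_{X-n}(x+n\cdot\omega)N_n .
\]
The coefficients are constant on $I_X(x)$, and the norm bound follows by the count used for \eqref{dsum}. The kernel is symmetric, since $\mu_{-X}(-y)=\mu_X(y)$ in case (C). Also $\Pi\mathcal C=0$, and the coefficient of $q_0$ in $\mathcal C_X(y_F)$ is $\mu_X$. So $F-\mathcal C$ is normal. Finally, $-\beta_n$ is the sum of $\mu_X(x+n\cdot\omega)$ over the sets $X\ni0$ with $X+n\not\subset\Lambda$.
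\end{proof}

\subsection{The iteration theorem}
We use the parameters
\[
\Theta=2^{s+2},\quad\theta_k=\Theta^k,\quad\kappa_0=5,\quad\kappa_{k+1}=\kappa_k-2/\theta_{k+1}\ge4,
\]
and write $\|\cdot\|_k$ for the norm with parameters $\kappa_k,\mathsf m_{\theta_k}$. Put $\epsilon_k=\|V\|_0\,\theta_k^{1-s}$. Note that $\|V\|_0\le C\ep$.

\begin{thm}\label{it}
If $\ep$ is small, there are symmetric kernels $W_k=-W_k^*$, $\mathcal R_k=\mathcal R_k^*$, $\mathcal C_k$ and normal kernels $D_k$, with $D_0=0$ and $\mathcal R_0=V$, such that
\begin{gather}
e^{\ad_{W_k}}(H_0+D_k+\mathcal R_k)=H_0+D_{k+1}+\mathcal R_{k+1}+\mathcal C_k,\label{step}\\
\|\mathcal R_k\|_k\le\epsilon_k,\quad\|W_k\|_k\le C\theta_k^\tau\epsilon_k,\quad\|D_{k+1}-D_k\|_{k+1}\le C\theta_k^{\tau+d+1}\epsilon_k.\label{est}
\end{gather}
All labels of $W_k$ and $D_{k+1}$ have $\ell\le2\theta_{k+1}$. The kernel $\mathcal C_k$ is given by Lemma \ref{ct} for a kernel $F_k=\mathcal S_{2\theta_{k+1}}F_k$ with $\|F_k\|_{k+1}\le C\theta_k^{\tau+1}\epsilon_k$.
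\end{thm}

\begin{proof}
Suppose that $D=D_k$ and $\mathcal R=\mathcal R_k$ have been constructed. Write $\theta=\theta_{k+1}$ and $\mathcal S=\mathcal S_\theta$. The norms $\|\cdot\|_i$ decrease in $i$, and $a+\tau+d+2-s=-1-r$. So the earlier steps give
\[
\|D\|_{\kappa_k,\ell^a\mathsf m_{\theta_k}}\le C\sum_{i<k}\theta_i^{a+\tau+d+1}\epsilon_i\le C\ep\le\min(c_0,1).
\]
Let $W=W_k$ be given by Lemma \ref{hom} with $A=\mathcal R$. By \eqref{loss}, $\|W\|_k\le C\theta^\tau\epsilon_k$. The homological equation says that
\[
\mathcal R+[W,H_0+D]=F+\mathcal R',
\]
where
\[
F=(1-\Pi)(\mathcal S\mathcal R+[W,D]),\qquad \mathcal R'=(1-\mathcal S)(\mathcal R+\Pi[W,D]).
\]
With $E=[W,H_0+D+\mathcal R]$ we therefore have
\[
e^{\ad_W}(H_0+D+\mathcal R)=H_0+D+F+\mathcal R'+\mathcal R'',\qquad
\mathcal R''=[W,\mathcal R]+\sum_{i\ge1}\frac{\ad_W^iE}{(i+1)!}.
\]
By \eqref{sm} and Lemma \ref{hom},
\[
\|\mathcal R'\|_{k+1}\le2(2/\Theta)^s\epsilon_k=\tfrac12\epsilon_{k+1}.
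\]
Lemma \ref{br} with $\zeta=1/\theta$ bounds $E$ and $F$ by $C\theta^{\tau+1}\epsilon_k$, in the norm with parameters $\kappa_k-1/\theta$ and $\mathsf m_{\theta_k}$. A second application gives
\[
\|\mathcal R''\|_{k+1}\le C\theta^{2\tau+2}\epsilon_k^2\le\tfrac12\epsilon_{k+1},
\]
because $\theta^{2\tau+2}\epsilon_k\le C\ep$. The labels of $W$ and $D$ have $\ell\le\theta$, so those of $F$ have $\ell\le2\theta$. Apply Lemma \ref{ct} to $F_k=F$, and put
\[
D_{k+1}=D+F-\mathcal C_k,\qquad\mathcal R_{k+1}=\mathcal R'+\mathcal R''.
\]
This gives \eqref{step} and \eqref{est}. The constants in \eqref{est} do not depend on $k$, since the earlier steps enter only through the first inequality of this proof.
\end{proof}

\section{Proof of Theorem \ref{nf}}\label{s4}

On labels with $\ell\le2\theta_{k+1}$ we have $\w_{\xi,r}\le C\theta_k^r\mathsf m_{\theta_{k+1}}$. So by \eqref{est}, $D_k$ converges to a normal kernel $D$ with $\|D\|_{4,\ell^a\w_{\xi,r}}\le C\ep$. For the same reason
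\begin{equation}\label{Wsum}
\|W_k\|_{4,\w_{\xi,r}}\le C\ep\,\theta_k^{-\tau-4d-5}.
\end{equation}
Hence $U=\lim_ke^{W_k^\Lambda}\cdots e^{W_0^\Lambda}$ exists, and it is a real neutral unitary.

Let $\w_{\xi,r}$ control $\w'$. We apply Lemma \ref{br} with $\zeta=1/\theta_{k+1}$ at the $k$-th factor. By \eqref{Wsum}, the limit $\mathcal U_iA=\lim_ke^{\ad_{W_k}}\cdots e^{\ad_{W_i}}A$ exists, and
\begin{equation}\label{conj}
\|\mathcal U_iA\|_{3,\w'}\le2\|A\|_{4,\w'} .
\end{equation}
We have $UA^\Lambda U^*=(\mathcal U_0A)^\Lambda$, and every label of $\mathcal U_0A$ contains a label of $A$.

By Lemma \ref{ct}, $\mathcal C_k^\Lambda=\mu_kN_\Lambda+B_k^\Lambda$, where $B_k$ has one-site labels within distance $2\theta_{k+1}$ of $\Lambda^c$, and
\[
|\mu_k|+\|B_k\|_{4,(1+h)\w_{\xi,r-1}}\le C\theta_k^{\tau+2}\epsilon_k .
\]
Restrict \eqref{step} to $\Lambda$ and iterate it. Since $N_\Lambda$ commutes with every $W_k^\Lambda$, and $\mathcal R_k^\Lambda\to0$, we obtain
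\[
U(H_0+V)^\Lambda U^*=(H_0+D+B)^\Lambda+\sum_k\mu_kN_\Lambda,\qquad B=\sum_k\mathcal U_{k+1}B_k .
\]
This is the first identity of the theorem, with $\mu=f(y_F)+\sum_k\mu_k$. The bound on $B$ follows from \eqref{conj}.

A neutral monomial $M$ with label $X$ satisfies $[M,P]=zM$ with $|z|\le|X|\ell(X)$. So $[W_k,P]$ is a kernel with the labels of $W_k$, and
\[
e^{W_k^\Lambda}Pe^{-W_k^\Lambda}=P+G_k^\Lambda,\qquad G_k=\sum_{i\ge0}\frac{\ad_{W_k}^i[W_k,P]}{(i+1)!}.
\]
The bound \eqref{Wsum} also holds with $\kappa_k$ in place of $4$. So Lemma \ref{br} gives $\|G_k\|_{4,\w_{\xi,r}}\le C\ep\,\theta_k^{-1}$. The second identity holds with $\Gamma=\sum_k\mathcal U_{k+1}G_k$, and \eqref{conj} bounds $\Gamma$. \qed

\section{Proof of Theorem \ref{dc}}\label{s5}

In the rest of the paper $x$ is fixed, and everything is conjugated by $U$. Thus $K=H_0+D$, the Hamiltonian is $\tilde H=(K+B)^\Lambda$, and $\langle\cdot\rangle$ is its Gibbs state. We drop the superscript $\Lambda$.

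We call a $\Lambda$-dependent kernel $A$ a \emph{boundary kernel} if $\|A\|_{1,1+h}$ is bounded uniformly in $\Lambda$. Then $\sum_{X\ni n}\|A_X\|_x\le C_A/h_n$ for $n\in\Lambda$.

For an integer $R\ge1$, the symbol $\chi_R$ stands for a quantity $Ce^{-cR}$ if $\xi>0$. If $\xi=0$, it stands for $CR^{-b}$ with $b\to\infty$ as $s\to\infty$. It may change from line to line. A site $n\in\Lambda$ is \emph{cold} if $u_n>\delta_R$. Put $p_n=\langle q_n\rangle$.

We begin with two lemmas that hold for all $\xi\ge0$.

\begin{lem}\label{cold}
If $T\le R^{-\tau-1}$, then $p_n\le\chi_R+CR^\tau/h_n$ for every cold site $n$.
\end{lem}

\begin{proof}
We use the energy-entropy inequality \cite[Theorem 5.3.15]{BR97},
\[
\langle O^*[\tilde H,O]\rangle\ge T\langle O^*O\rangle\log\frac{\langle O^*O\rangle}{\langle OO^*\rangle},
\]
whose right side is $0$ for $T=0$. Take $O=b_n$. For a neutral monomial $M=b_S^*b_{S'}$, the operator $b_n^*[M,b_n]$ equals $-M$ if $n\in S$, and $0$ otherwise. Hence
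\[
|v_n|p_n\le Tp_n\log(1/p_n)+\sum_{n\in X\subset\Lambda}\ \sum_{M:\,n\in S}|c_M||\langle M\rangle| ,
\]
where the $c_M$ are the coefficients of $D_X$ and of $B_X$.

For a cold site $|v_n|/T\ge cR$. So the first term on the right is at most
\[
\tfrac12|v_n|p_n+Te^{-|v_n|/2T}\le\tfrac12|v_n|p_n+\chi_R .
\]
The terms of $B$ contribute at most $C/h_n$, and the terms of $D$ with $\ell(X)>R$ at most $\chi_R$.

Now let $\ell(X)\le R$. A hard monomial satisfies $M=q_mMq_{m'}$ for some $m,m'\in X$ with $u_m,u_{m'}>\delta_X$. These sites are cold, and
\[
|\langle M\rangle|\le\sqrt{p_mp_{m'}}\le\delta_X^{-1}\max(u_mp_m,u_{m'}p_{m'}).
\]
The soft monomial $q_n$ contributes at most $C\dd_Xu_np_n$, by Lemma \ref{soft}. With $\zeta_n=\chi_R+1/h_n$ we have shown that
\[
u_np_n\le C\zeta_n+C\sum_{n\in X\subset\Lambda,\ \ell(X)\le R}\dd_X\max_{m\in X\text{ cold}}u_mp_m .
\]
For $m,n\in X$ we have $\zeta_m\le(1+\ell(X))\zeta_n$. By \eqref{dsum}, the maximum $\mathsf z$ of $u_np_n/\zeta_n$ over the cold sites therefore satisfies $\mathsf z\le C+C\ep\mathsf z$. So $\mathsf z\le C$ if $\ep_0$ is small. Divide by $u_n>\delta_R$.
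\end{proof}

We will use the following consequences of the Cauchy--Schwarz inequality. If $M=q_mMq_{m'}$, then for every operator $A$,
\begin{equation}\label{CS}
|\langle M\rangle|\le\sqrt{p_m},\qquad|\langle[M,A]\rangle|\le(\sqrt{p_m}+\sqrt{p_{m'}})\|A\| .
\end{equation}
Lemma \ref{cold} is always used with $R$ large, and it implies that
\begin{equation}\label{pzero}
p_n\to0\quad\text{as }\Lambda\uparrow\Z^d,\ T\to0,\quad\text{whenever }v_n\ne0 .
\end{equation}

\begin{rem}\label{gapless}
Let $T=0$. By equidistribution, the fraction of sites of a large cube with $v_n<0$ tends to $\rho$, and the fraction that are not cold tends to $O(\delta_R)$. Since $U$ is neutral, Lemma \ref{cold} shows that the density tends to $\rho$.

Next let $v_n\ne0$. Then $\langle b_nb_n^*\rangle\to1$, and $\limsup\langle b_n[\tilde H,b_n^*]\rangle\le C|v_n|$. Indeed, a label $X\ni n$ of $D$ in which $n$ is not resonant contributes at most $2\|D_X\|_x\le C\dd_Xu_n$. Soft terms obey the same bound by Lemma \ref{soft}. The remaining terms of $D$ contain a nonresonant site other than $n$, and tend to zero by \eqref{pzero}, as do the terms of $B$. So $b_n^*$ changes the particle number at a cost $O(|v_n|)$, which can be arbitrarily small.
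\end{rem}

Put $\w_*=\w_{\xi/2,r/2}$.

\begin{lem}\label{inv}
Let $k\ge1$, and assume $k\le r/2\tau$ if $\xi=0$. There are real kernels $\Gamma_0=\Gamma,\Gamma_1,\dots,\Gamma_k$ and $\Xi_0,\dots,\Xi_{k-1}$, independent of $\Lambda$, such that $\Gamma_1^*=-\Gamma_1$ and
\begin{gather}
\Gamma_i=[\tilde H,\Gamma_{i+1}]+\Xi_i-[B,\Gamma_{i+1}],\qquad\Pi\Xi_i=0,\label{rec}\\
\|\Gamma_i\|_{3,\w_*}\le C(Ck^\tau)^i,\qquad\|\Xi_i\|_{2,\w_*}\le C(Ck^\tau)^{i+1}.\nonumber
\end{gather}
The norms $\|[B,\Gamma_{i+1}]\|_{2,1+h}$ are bounded uniformly in $\Lambda$.
\end{lem}

\begin{proof}
Let $\Gamma_{i+1}$ be given by Lemma \ref{hom} with $A=\Gamma_i$ and $\theta=\infty$. That lemma applies to all weights $\w_{\xi',r'}$ with $0\le\xi'\le\xi$ and $0\le r'\le r$. By \eqref{loss}, each step costs a factor $\ell^\tau$. If $\xi>0$, we absorb it by lowering $\xi'$ by $\xi/2k$, at the price of a factor $Ck^\tau$. If $\xi=0$, we lower $r'$ by $\tau$. Put
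\[
\Xi_i=\Gamma_i-[K,\Gamma_{i+1}]=(1-\Pi)(\Gamma_i+[\Gamma_{i+1},D]).
\]
Lemma \ref{br} bounds $\Xi_i$ and $[B,\Gamma_{i+1}]$.
\end{proof}

Let now $\xi>0$. We need the Lieb--Robinson bound for lattice fermions \cite{NSY18}, in the following form. Suppose that a self-adjoint, possibly time-dependent kernel has bounded norm $\|\cdot\|_{1,e^{\xi'\ell}}$ for some $\xi'>0$. Then, in every $\Lambda$, the evolution $O(t)$ over a time interval of length $t$ satisfies
\[
\|[O(t),O']\|\le C|Z|\,\|O\|\|O'\|\,e^{Ct-c\dist(Z,X)}
\]
for even $O,O'$ supported in $Z,X$. The constants depend only on $d$, $\xi'$ and the bound on the norm. One may add arbitrary terms $z_n(t)N_n$ to the Hamiltonian, since a gauge transformation removes them without changing supports or operator norms.

Fix the bond $\{n,m\}$. In what follows constants may depend on $|n-m|$. By \eqref{conj}, $\tilde j=UjU^*$ is given by a kernel with finite norm $\|\cdot\|_{3,e^{\xi\ell}}$, all of whose labels contain $n$. Summing the Lieb--Robinson bound over these labels shows that $A=\tilde j(t)$ satisfies
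\begin{equation}\label{LR}
\|A\|\le C,\qquad\|[A,O']\|\le C\|O'\|\min\big(1,e^{Ct-c\dist(n,X)}\big)
\end{equation}
for all even $O'$ supported in $X$. Let $A$ be any neutral operator satisfying \eqref{LR}. Assigning to each label its point closest to $n$, and replacing $P$ by $P-n_1N_\Lambda$, we get for every kernel $G$
\begin{equation}\label{LRsum}
\|[A,G]\|\le C(1+t)^d\|G\|_{1,1},\qquad\|[A,P]\|\le C(1+t)^{d+1}.
\end{equation}

\begin{lem}\label{inert}
Fix $t$, and let $A$ be neutral operators, depending on $\Lambda$, that satisfy \eqref{LR}. Let $G$ be $P$, or a boundary kernel, or a fixed kernel with $\|G\|_{1,1}<\infty$ and $\Pi G=0$. Then $\langle[A,G]\rangle\to0$ as $\Lambda\uparrow\Z^d$ and $T\to0$.
\end{lem}

\begin{proof}
By \eqref{LR}, the terms of $G$ far from $n$ contribute a uniformly small amount. For a boundary kernel, the terms within a fixed distance of $n$ have total norm tending to zero. In the other two cases it suffices to treat a single monomial.

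For a hard monomial, and for $q_k$ with $v_k\ne0$, use \eqref{CS} and \eqref{pzero}. There is at most one site $k_0$ with $v_{k_0}=0$. Since $A$ is neutral,
\[
[A,N_{k_0}]=-\sum_{k\ne k_0}[A,N_k],
\]
and \eqref{LR} reduces this case to the previous one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dc}]
Put
\[
F_G(t)=\langle[\tilde j(t),G]\rangle,\qquad\hat F_G=\int_0^\infty e^{-\eta t}F_G(t)\,dt .
\]
Then $\sigma_{nm}(\eta)=i(\hat F_P+\hat F_\Gamma)$. The state is invariant, so $F_{[\tilde H,G]}=iF_G'$.

Apply Lemma \ref{inv} with $k=d+2$. By Lemma \ref{inert}, \eqref{LRsum} and dominated convergence, $\hat F_G=o(1)$ when $G$ is $P$, $\Xi_l$ or $[B,\Gamma_{l+1}]$. So \eqref{rec} and an integration by parts give
\[
\hat F_{\Gamma_l}=-iF_{\Gamma_{l+1}}(0)+i\eta\hat F_{\Gamma_{l+1}}+o(1).
\]
Therefore
\[
\sigma_{nm}(\eta)=\sum_{l=0}^{k-1}(i\eta)^lF_{\Gamma_{l+1}}(0)+i(i\eta)^k\hat F_{\Gamma_k}+o(1).
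\]
By \eqref{LRsum}, $|F_{\Gamma_l}(0)|\le C$ and $|\hat F_{\Gamma_k}|\le C\eta^{-d-1}$. So every term other than $F_{\Gamma_1}(0)$ is $O(\eta)+o(1)$.

Finally, $\tilde j$ is self-adjoint and purely imaginary, while $\Gamma_1$ is real and anti-self-adjoint. Hence $[\tilde j,\Gamma_1]$ is self-adjoint and purely imaginary. Its expectation in the real state $\langle\cdot\rangle$ is zero. Thus $F_{\Gamma_1}(0)=0$.
\end{proof}

\section{Proof of Theorem \ref{mott}}\label{s6}

For an operator $A$, define $\Sigma_A$ by \eqref{Sigma} with $A$ in place of $P$, using the eigenbasis of $\tilde H$. Then $|A|_\nu=\Sigma_A([-\nu,\nu])^{1/2}$ is a seminorm, and
\[
|[\tilde H,A]|_\nu\le\nu|A|_\nu,\qquad|A|_\nu^2\le|A|_\infty^2=|\Lambda|^{-1}\langle[A^*,[\tilde H,A]]\rangle .
\]
The last formula shows that no clustering of the Gibbs state will be needed. It also shows that $\Sigma_{\Lambda,T}$ has bounded mass. So we may assume that
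\[
R=\big\lfloor\min(\nu^{-1/\tau},T^{-1/(\tau+1)})\big\rfloor
\]
is large. It suffices to prove that $\limsup|P+\Gamma|_\nu\le\chi_R$.

\begin{lem}\label{dbl}
As $l\to\infty$, the following hold.
\begin{itemize}
\item[(i)] $|A|_\infty\le C\|A\|_{2,1}$ for every kernel $A$.
\item[(ii)] $|A|_\infty\to0$ if $\|A\|_{2,1+h}$ is bounded.
\item[(iii)] $\limsup|Q|_\infty\le\chi_R$ if $Q=\sum z_nN_n$ and $|z_n-z_m|\le|n-m|$.
\item[(iv)] $\limsup|A|_\infty\le\chi_R\|A\|_{2,\w_*}$ if $A$ is a fixed kernel with $\Pi A=0$.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma \ref{br}, $\|[K+B,A]\|_{1,1}\le C\|A\|_{2,1}$. A monomial with label $X$ commutes with all terms whose labels miss $X$. Hence
\begin{equation}\label{key}
|A|_\infty^2\le\frac{C\|A\|_{2,1}}{|\Lambda|}\sum_{n\in\Lambda}\ \sum_{n\in X\subset\Lambda}\ \sum_M|c_M|\sup_{\|A'\|\le1}|\langle[M^*,A']\rangle| .
\end{equation}
The supremum is at most $2$, which gives (i). The average of $1/h_n$ over the cube tends to zero, which gives (ii).

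For (iii), a neutral monomial with label $X$ satisfies $[Q,M]=z(M)M$ with $|z(M)|\le|X|\ell(X)$. So $[Q,[\tilde H,Q]]$ is obtained from $K+B$ by multiplying each monomial by $-z(M)^2$. This kills $H_0$ and the soft terms of $D$. Per unit volume, $B$ contributes $o(1)$, and the labels of $D$ with $\ell>R$ contribute $\chi_R$. The other terms are hard and have $\ell\le R$, so their nonresonant sites are cold. By \eqref{CS} and Lemma \ref{cold}, they contribute $\chi_R+o(1)$.

For (iv), split $A$ into three parts. The labels with $\ell>R$ are handled by (i). For the hard monomials with $\ell\le R$, the supremum in \eqref{key} is at most $\chi_R+C_Rh_n^{-1/2}$, by \eqref{CS} and Lemma \ref{cold}. The remaining soft terms add up to a constant plus $\sum z_nN_n$, with $|z_n|\le\|A\|_{2,\w_*}$, and are handled by (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mott}]
Iterating \eqref{rec}, we get
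\[
|P+\Gamma|_\nu\le|P|_\infty+\sum_{i<k}\nu^i\big(|\Xi_i|_\infty+|[B,\Gamma_{i+1}]|_\infty\big)+\nu^k|\Gamma_k|_\infty .
\]
Since $\nu\le R^{-\tau}$, Lemmas \ref{inv} and \ref{dbl} give
\[
\limsup_{l\to\infty}|P+\Gamma|_\nu\le\chi_Rk^\tau\sum_{i<k}\big(C(k/R)^\tau\big)^i+C\big(C(k/R)^\tau\big)^k .
\]
If $\xi>0$, take $k=\lfloor cR\rfloor$ with $c$ so small that $C(k/R)^\tau\le e^{-1}$. If $\xi=0$, take $k=\lfloor r/2\tau\rfloor$. In both cases the right side is $\chi_R$.
\end{proof}

\section{Proof of Theorem \ref{field}}\label{s7}

Put $\lambda=\mathcal E+\eta$ and $\mathsf e(t)=\mathcal Eg(\eta t)$. Since $\|j\|\le1$, we may assume that $\lambda$ is small in terms of $k$ and $g$.

We say that a time-dependent kernel is $O(\lambda^i)$ if, for every $b\ge0$, its $b$-th time derivative is bounded by $C_b\lambda^{i+b}$ in a norm $\|\cdot\|_{\kappa,e^{\xi'\ell}}$ with $\kappa>1$ and $\xi'>0$. Only finitely many derivatives will be used. Each of the finitely many steps below lowers $\kappa$ and $\xi'$ slightly.

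We claim that, for $i=1,\dots,k$, a time-dependent unitary change of frame brings the Hamiltonian to the form
\begin{equation}\label{frame}
\hat H(t)=K-\mathsf e(t)P+\Xi(t)+G(t)+\hat B(t)
\end{equation}
with the following properties.
\begin{itemize}
\item The kernels $\Xi=O(\lambda)$ and $G=O(\lambda^i)$ are self-adjoint and independent of $\Lambda$, and $\Pi\Xi=0$.
\item $\hat B$ is bounded in a norm with weight $(1+h)e^{\xi'\ell}$.
\item For $t\le0$ we have $G=0$, and the change of frame is $U$. For $t\ge1/\eta$ the change of frame, $\Xi$ and $G$ are real and constant in time.
\end{itemize}
The term $\mu N_\Lambda$ does not affect neutral observables. So for $i=1$, Theorem \ref{nf} gives \eqref{frame} with $\Xi=0$, $G=-\mathsf e\Gamma$ and $\hat B=B$.

Given \eqref{frame}, let $W(t)$ be given by Lemma \ref{hom} with $A=G(t)$ and $\theta=\infty$. Then $W=-W^*=O(\lambda^i)$ and $\Pi(G-[K,W])=0$. The further change of frame $e^{W(t)}$ replaces $\hat H$ by
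\[
e^{\ad_W}\hat H+\sqrt{-1}\sum_{b\ge0}\frac{\ad_W^b\dot W}{(b+1)!}.
\]
We add $G-[K,W]$ to $\Xi$, and replace $\hat B$ by $e^{\ad_W}\hat B$. The remaining new terms are $\mathsf e[W,P]$, $[W,\Xi+G]$, $\dot W$ and commutators containing $W$ or $\dot W$ at least twice. By Lemma \ref{br} they are $O(\lambda^{i+1})$, and their sum is the new $G$. For $t\le0$ we have $W=0$. For $t\ge1/\eta$, $W$ is real and $\dot W=0$. This proves the claim.

Take $i=k$ and $t\ge1/\eta$, and let $\hat j$ be the image of $j$ in the final frame. It is self-adjoint and purely imaginary, so $\langle\hat j\rangle=0$. By \eqref{conj} and Lemma \ref{br}, it is given by an exponentially decaying kernel whose labels contain $n$.

Let $A(t')$ be the Heisenberg evolution of $\hat j$ under $\hat H$, from time $t'$ to time $t$. It is neutral and satisfies \eqref{LR}. We have $A(t)=\hat j$, and the current we seek is $\langle A(0)\rangle$. Also $\partial_{t'}A=-\sqrt{-1}[\hat H(t'),A]$. Since $\langle[K+B,A]\rangle=0$,
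\[
|\langle A(0)\rangle|\le\int_0^t\big|\big\langle[-\mathsf e(t')P+\Xi(t')+\hat B(t')-B+G(t'),\,A(t')]\big\rangle\big|\,dt' .
\]
By Lemma \ref{inert}, \eqref{LRsum} and dominated convergence, the contributions of $P$, $\Xi$, $\hat B$ and $B$ tend to zero. By \eqref{LRsum}, the contribution of $G$ is at most $C\lambda^kt(1+t)^d$. Since $t\ge1$, this proves the theorem. \qed

\appendix
\section{}

\begin{proof}[Proof of Lemma \ref{thr}]
For $m\in\Z^d$ and $k\ge1$, the set of $\delta$ with
\[
|u(y_F+m\cdot\omega)-\delta k^{-\tau}|\le c\,k^{-\tau-2}\langle m\rangle^{-d-1}
\]
has measure at most $2ck^{-2}\langle m\rangle^{-d-1}$. For small $c$ these sets do not cover $[\gamma/16L^2,\gamma/8L^2]$. Choose $\delta$ in this interval and outside all of them.

Let $0\in X$, $m\in X$ and $k\le\ell(X)$. Then $|u(y_F+m\cdot\omega)-\delta_k|>c\,\ell(X)^{-a_0}$, and $u$ is $1$-Lipschitz. In case (M), \eqref{DC} also gives $\|y_F+m\cdot\omega\|_\T\ge\gamma\ell(X)^{-\tau}$. So any $c_1\le\min(c,\delta/2)$ works.
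\end{proof}

\begin{proof}[Proof of Lemma \ref{br}]
When a product of two monomials is put in normal order, the number of terms at most doubles at each common site, through $bb^*=1-q$. So the norm of $[W_Y,A_X]$ at the label $X\cup Y$ is at most $2\cdot2^{|X\cap Y|}\|W_Y\|_x\|A_X\|_x$. Since $\kappa-\zeta\ge1$,
\[
2^{|X\cap Y|}e^{(\kappa-\zeta)|X\cup Y|}\le e^{(\kappa-\zeta)(|X|+|Y|)} .
\]
We sum over the intersecting pairs whose union contains a given site. If the site is in $X$, the sum over $Y$ is at most $|X|\,\|W\|_{\kappa,\w}$, and $|X|e^{-\zeta|X|}\le\zeta^{-1}$. The case of a site in $Y$ is the same with the roles exchanged. This gives the first bound.

Applying it $i$ times with $\zeta/i$ in place of $\zeta$, and using $i^i\le e^ii!$, we get
\[
\frac1{i!}\|\ad_W^iA\|_{\kappa-\zeta,\w'}\le\big(12\zeta^{-1}\|W\|_{\kappa,\w}\big)^i\|A\|_{\kappa,\w'} .
\]
The second bound follows by summing a geometric series.
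\end{proof}

\end{document}
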